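\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{mydef}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Global well-posedness of the derivative NLS hierarchy in $L^2$\\ by the inverse scattering transform method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every equation of the derivative nonlinear Schr\"odinger hierarchy on the line, scalar or matrix-valued, is globally well-posed in the scaling-critical space $L^2(\R)$. Nothing is assumed about the size or decay of the data, or about eigenvalues and resonances. The solution is characterized by the requirement that a quotient of Jost matrices be an entire function. Integer Sobolev norms stay bounded for all time, uniformly over the hierarchy. Critical well-posedness was previously known for a single member of this family, the scalar derivative NLS equation.
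\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the initial-value problem for the derivative nonlinear Schr\"odinger (DNLS) equation
\begin{equation}\label{dnls}
iu_t+u_{xx}+i(uu^*u)_x=0,\qquad u|_{t=0}=u_0,\qquad x\in\R,
\end{equation}
and for all higher equations of its hierarchy. The unknown is a complex $p\times q$ matrix. For $p=q=1$ this is the usual DNLS equation. For $q=1$ it is the coupled system of Morris \& Dodd \cite{MD}, and the general case belongs to the class introduced by Fordy \cite{F}. The next scalar equation of the hierarchy is
\begin{equation}\label{third}
u_t+u_{xxx}+\big(3i|u|^2u_x-\tfrac32|u|^4u\big)_x=0 .
\end{equation}
All these equations conserve the mass $M(u)=\int_\R\tr(u^*u)\,dx$. They are invariant under $u(x)\mapsto r^{1/2}u(rx)$ combined with a dilation of time, so $L^2(\R)$ is their common critical space.

For the scalar equation \eqref{dnls}, conservation laws give global $H^1$ solutions if $M<2\pi$ (Hayashi \& Ozawa \cite{HO}) and, more generally, if $M<4\pi$ (Wu \cite{W}). Pelinovsky \& Shimabukuro \cite{PS} and Liu, Perry \& Sulem \cite{LPS} replaced smallness by a spectral hypothesis. They used the inverse scattering transform to construct global solutions in weighted Sobolev spaces, for data without eigenvalues and resonances. Solitons were added in \cite{PSS}, and Jenkins, Liu, Perry \& Sulem \cite{JLPS} treated all data with $u_0\in H^2$ and $x^2u_0\in L^2$. The weights are needed there to define the reflection coefficient and to solve a Riemann--Hilbert problem.

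Later progress avoided the inverse problem. Bahouri \& Perelman proved global well-posedness in $H^{1/2}(\R)$ \cite{BP} and recently in $H^1$ on the circle \cite{BP2}. Equicontinuity of orbits was established in \cite{KNV,HKV}, and bounds on higher Sobolev norms in \cite{BLP}. Finally, Harrop-Griffiths, Killip, Ntekoume \& Vi\c san \cite{HKNV} reached $L^2(\R)$ by the method of commuting flows.

Much less is known beyond this one equation. The equicontinuity theorem of \cite{HKV} covers the whole scalar hierarchy, but the convergence argument of \cite{HKNV} rests on local smoothing estimates specific to \eqref{dnls}. For the scalar equation of order $2j$, the best result in Sobolev spaces known to us is local well-posedness in $H^{j/2}$, due to Adams \cite{A}. The corresponding step for the Korteweg--de Vries hierarchy required substantial new work \cite{BKV,KKL}. For the coupled systems we know of no global result for arbitrary large data.

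We show that the inverse scattering transform solves all these problems at once, for all data in $L^2$. The spectral problem is that of Kaup \& Newell \cite{KN},
\begin{equation}\label{lax}
\psi_x=U\psi,\qquad U=-i\lambda^2\sigma+\lambda Q,\qquad
\sigma=\begin{bmatrix}I_p&0\\0&-I_q\end{bmatrix},\qquad
Q=\begin{bmatrix}0&u\\-u^*&0\end{bmatrix}.
\end{equation}
We write $z=\lambda^2$ throughout. Let $u\in H^\infty=\bigcap_kH^k(\R)$, and let $\Pi=\sum_{k\ge0}\Pi_k\lambda^{-k}$ be the formal series with $\Pi_0=\sigma$, $\Pi^2=I$ and $\Pi_x=[U,\Pi]$. With $\Pi_{-1}=0$, this means
\begin{equation}\label{rec}
\partial_x\Pi_{k-1}=-i[\sigma,\Pi_{k+1}]+[Q,\Pi_k]\quad(k\ge0),\qquad
\sigma\Pi_k+\Pi_k\sigma=-\sum_{0<j<k}\Pi_j\Pi_{k-j}\quad(k\ge1).
\end{equation}
The series exists (Lemma \ref{expansion}), and \eqref{rec} determines each $\Pi_k$ as a polynomial in $Q$ and its derivatives. By uniqueness, $\Pi_k$ is Hermitian, block diagonal for even $k$, and off-diagonal for odd $k$. For instance, $\Pi_1=iQ$ and $\Pi_3=-\frac12\sigma Q_x+\frac i2Q^3$.

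Let $\mathcal P_d$ be the space of real polynomials $\omega(z)=\sum_{n=1}^d\alpha_nz^n$, and let $\mathcal P=\bigcup_d\mathcal P_d$. The DNLS hierarchy consists of the equations
\begin{equation}\label{hier}
Q_t=-i\sum_{n=1}^d\alpha_n\,\partial_x\Pi_{2n-1},\qquad \omega\in\mathcal P .
\end{equation}
The phases $\omega=2z^2$ and $\omega=4z^3$ give \eqref{dnls} and \eqref{third}.

\begin{mydef}\label{defJ}
Let $u\in L^2(\R)$ and $\im z>0$. The Jost matrix $J_u(x;\lambda)=[\varphi,\phi]$, with $p$ columns in $\varphi$ and $q$ columns in $\phi$, is defined by requiring that $J_ue^{-izx\sigma}$ solve \eqref{lax} and that
$$
\varphi\to\begin{bmatrix}I_p\\0\end{bmatrix}\ \text{as }x\to-\infty,\qquad
\phi\to\begin{bmatrix}0\\I_q\end{bmatrix}\ \text{as }x\to+\infty .
$$
For $\im z<0$ the two ends of the line are exchanged. The determinant $a_u(\lambda)=\det J_u(x;\lambda)$ does not depend on $x$.
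\end{mydef}

\begin{thm}\label{main}
For every $u\in L^2(\R)$ and $\omega\in\mathcal P$ there is exactly one $w\in L^2(\R)$ for which
\begin{equation}\label{Phi}
\Phi(\lambda)=J_w(0;\lambda)\,e^{-i\omega(\lambda^2)\sigma}\,J_u(0;\lambda)^{-1}
\end{equation}
extends to an entire function of finite order. The maps $S_\omega:u\mapsto w$ have the following properties.
\begin{enumerate}
\item[(i)] $S_0$ is the identity, $S_\omega S_{\tilde\omega}=S_{\omega+\tilde\omega}$, and $M(S_\omega u)=M(u)$.
\item[(ii)] If $u_0\in H^\infty$, then $u(t)=S_{t\omega}u_0$ belongs to $C^\infty(\R;H^\infty)$ and solves \eqref{hier}. Any solution with the same data that is continuous in time with values in $H^\infty$ coincides with it.
\item[(iii)] For all integers $d\ge1$ and $k\ge0$, the map $(\omega,u)\mapsto S_\omega u$ is continuous from $\mathcal P_d\times H^k$ to $H^k$.
\item[(iv)] If $\|u\|_{H^k}\le\rho$, then $\|S_\omega u\|_{H^k}\le C_k(\rho)$ for all $\omega\in\mathcal P$.
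\end{enumerate}
In particular, every equation \eqref{hier} is globally well-posed in $L^2(\R)$: the solution map on $H^\infty$ extends uniquely to a continuous map from $L^2(\R)$ to $C(\R;L^2(\R))$.
\end{thm}

\begin{remark}
For decaying data without eigenvalues and resonances, as in \cite{PS}, the matrix $J_u$ has a jump across $\R\cup i\R$. Condition \eqref{Phi} then says that the jump matrix of $J_w$ is that of $J_u$ conjugated by $e^{-i\omega\sigma}$, which is the classical evolution of the reflection coefficient. The condition itself involves neither boundary values nor norming constants. It therefore keeps its meaning for every $L^2$ potential.
\end{remark}

\begin{remark}
For $p=q=1$ and $\omega=2z^2$, Theorem \ref{main} recovers the well-posedness theorem of \cite{HKNV}. We do not use that theorem, or any local well-posedness or smoothing estimate. For $p=q=1$, the estimates behind (iv) are due to \cite{BP,KNV,HKV,BLP}.
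\end{remark}

\begin{remark}
Continuity in $L^2$ cannot be improved to Lipschitz continuity, even for the scalar equation \eqref{dnls} \cite{BL}. As in \cite{KV,KKL}, rough solutions are understood as limits of smooth ones, since the nonlinear terms of \eqref{hier} are not defined on $L^2$. We do not describe the range of the map $u\mapsto J_u$.
\end{remark}

The proof has three steps. First, Liouville's theorem gives uniqueness for a weak form of \eqref{Phi}. This is an argument of Borg--Marchenko type; compare \cite{Be}. Second, we replace $\omega$ by rational functions. The resulting flows are ordinary differential equations in $L^2$, and are versions of the commuting flows of Killip \& Vi\c san \cite{KV,KNV}. The weak form of \eqref{Phi} survives weak limits, by the Phragm\'en--Lindel\"of principle. Third, a weak limit can only lose mass. But the weak form of \eqref{Phi} is symmetric in $u$ and $w$, so uniqueness for the reversed problem shows that no mass is lost. The idea of describing an integrable flow by the action of entire matrix functions on Weyl solutions comes from Segal \& Wilson \cite{SW}, Remling \cite{R} and Kotani \cite{K}.

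Section 2 treats the direct scattering transform in $L^2$. Section 3 formulates the inverse problem and proves uniqueness. Section 4 constructs approximate solutions and passes to the limit. Theorem \ref{main} is proved in Section 5.

\section{Direct scattering transform}

We write $\eta=\im z$ and
$$
\Omega=\{\lambda:\ \eta\ne0\},\qquad \Omega_\delta=\{\lambda\ne0:\ |\eta|\ge\delta|z|\},\quad 0<\delta\le1 .
$$
Matrices carry the Hilbert--Schmidt norm, and all constants may depend on $p$ and $q$. The Fourier transform is unitary. The upper and lower blocks of $\varphi,\phi,\psi$ are marked by the subscripts $1$ and $2$.

Let $T_u(x;\lambda)$ be the matrix solution of \eqref{lax} with $T_u(0;\lambda)=I$. By Gronwall's inequality, $T_u$ and $T_u^{-1}$ are entire in $\lambda$, of order at most two, and $T_u(x;0)=I$. We shall use that
\begin{equation}\label{weakT}
u_n\rightharpoonup u\ \text{ in }L^2\quad\Longrightarrow\quad T_{u_n}(x;\lambda)\to T_u(x;\lambda).
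\end{equation}
Indeed, $T_{u_n}(\cdot;\lambda)$ is bounded in $H^1_{\rm loc}$. Subsequences converge locally uniformly, and one can pass to the limit in the integral form of \eqref{lax}.

\subsection{Jost functions}

\begin{lem}\label{jost}
For $u\in L^2$ the Jost matrix exists, is unique, and is holomorphic in $\Omega$. If $M(u),M(v)\le M$ and $\lambda\in\Omega_\delta$, then
\begin{equation}\label{Jbound}
\|J_u\|_{L^\infty}\le C,\qquad \|J_u-J_v\|_{L^\infty}\le C\|u-v\|_{L^2},\qquad
|[J_u,\sigma]|\le C|\lambda|\,\big(e^{-2|\eta\,\cdot|}*|u|\big),
\end{equation}
where $C=C(M,\delta)$. For fixed $\lambda$, the maps $u\mapsto J_u\in L^\infty$ and $u\mapsto[J_u,\sigma]\in L^2$ are smooth on $L^2$.
\end{lem}

\begin{proof}
We treat $\phi$ for $\eta>0$; the other three cases are the same. Definition \ref{defJ} is equivalent to
\begin{equation}\label{volterra}
\phi_1(x)=-\lambda\int_x^\infty e^{2iz(y-x)}u\phi_2\,dy,\qquad
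\phi_2(x)=I+\lambda\int_x^\infty u^*\phi_1\,dy .
\end{equation}
Eliminating $\phi_1$ gives a Volterra equation for $\phi_2$ whose kernel is bounded by
$$
h(s)=|z|\,|u(s)|\int_{-\infty}^se^{-2\eta(s-y)}|u(y)|\,dy,\qquad \|h\|_{L^1}\le\frac{|z|M}{2\eta}.
$$
The $n$-th term of the Neumann series is at most $C\|h\|_{L^1}^n/n!$, and the homogeneous equation has only the zero solution. This bounds $\phi_2$, and the first equation in \eqref{volterra} then bounds $\phi_1$. The same estimates hold when $u^*$ is replaced by an independent function in $L^2$. The remaining assertions follow from Cauchy's estimates for the resulting entire function on $L^2\times L^2$.
\end{proof}

By \eqref{Jbound}, the off-diagonal blocks of $J_u$ vanish as $|x|\to\infty$. Hence $a_u=\det\phi_2(-\infty)$ for $\eta>0$. Where $a_u(\lambda)\ne0$, we put
$$
\Pi_u(x;\lambda)=J_u\sigma J_u^{-1}=\sigma+[J_u,\sigma]J_u^{-1}.
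$$
Then $\partial_x\Pi_u=[U,\Pi_u]$ and $\Pi_u-\sigma\in H^1(\R)$.

We will repeatedly use the following fact:
\begin{equation}\label{diag}
e^{-izx\sigma}De^{izx\sigma}\ \text{ is bounded in }x\in\R\ \text{ only if the constant matrix $D$ is block diagonal.}
\end{equation}
If $X$ solves $X_x=[U,X]$, then $J_u^{-1}XJ_u$ has this form. So $\Pi_u$ is the only bounded solution that tends to $\sigma$ at $+\infty$. Since $U(-\lambda)=\sigma U(\lambda)\sigma$ and $U(\bar\lambda)^*=-U(\lambda)$, it follows that
\begin{equation}\label{sym}
\Pi_u(-\lambda)=\sigma\Pi_u(\lambda)\sigma,\qquad \Pi_u(\bar\lambda)=\Pi_u(\lambda)^*,
\end{equation}
whenever both sides are defined.

\begin{lem}\label{expansion}
For $u\in H^\infty$ define
\begin{equation}\label{mk}
m_0=\frac{u}{2i},\qquad 2i\,m_{k+1}=-\partial_xm_k+\sum_{j=0}^km_ju^*m_{k-j},\qquad I_k(u)=\int_\R\tr(u^*m_k)\,dx .
\end{equation}
For every $K$, as $\lambda\to\infty$ in $\Omega_\delta$,
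\begin{equation}\label{exp}
a_u=\exp\Big(\pm\sum_{k<K}I_kz^{-k}+O(|z|^{-K})\Big),\qquad
\Big\|\Pi_u-\sum_{k<K}\Pi_k\lambda^{-k}\Big\|_{H^1}=O(|\lambda|^{-K}),
\end{equation}
where $\pm$ is the sign of $\eta$. The errors are uniform on bounded subsets of $H^\infty$.
\end{lem}

\begin{proof}
Consider the Riccati equations
\begin{equation}\label{ric}
m_x=-2izm+\lambda u+\lambda mu^*m,\qquad n_x=2izn-\lambda u^*-\lambda nun .
\end{equation}
The operators $(\partial_x\pm2iz)^{-1}$ have norm at most $1/(2|\eta|)$ on the algebra $H^1$. For large $\lambda\in\Omega_\delta$, each equation is therefore a fixed point problem in the unit ball of $H^1$, with Lipschitz constant $O(|\lambda|^{-1})$. The sum $\sum_{k<K}m_k\lambda^{-2k-1}$ solves the first equation with an error $O(|\lambda|^{1-2K})$. Hence it differs from $m$ by $O(|\lambda|^{-1-2K})$. The function $n$ is expanded in the same way. The expansions are the same in all four quadrants.

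Solve $\partial_x\phi_2=-\lambda u^*m\phi_2$ and $\partial_x\varphi_1=\lambda un\varphi_1$, with limit $I$ at the ends prescribed in Definition \ref{defJ}. By uniqueness,
$$
J_u=N\begin{bmatrix}\varphi_1&0\\0&\phi_2\end{bmatrix},\qquad N=\begin{bmatrix}I&m\\n&I\end{bmatrix}.
$$
Thus $a_u=\exp(\pm\lambda\int\tr(u^*m)\,dx)$ and $\Pi_u=N\sigma N^{-1}$, and both have complete expansions. The coefficients of $\Pi_u$ satisfy \eqref{rec}, because $\Pi_u^2=I$ and $\partial_x\Pi_u=[U,\Pi_u]$.
\end{proof}

\begin{cor}\label{limits}
Let $u\in L^2$. In $\Omega_\delta$, we have $J_u\to I$ as $\lambda\to0$, and $a_u-e^{\mp iM(u)/2}\to0$ as $\lambda\to\infty$.
\end{cor}

\begin{proof}
For $u\in C_c^\infty$ use \eqref{volterra}, \eqref{exp} and $I_0=M/(2i)$. The general case follows from the Lipschitz bound in \eqref{Jbound}, which is uniform in $\Omega_\delta$.
\end{proof}

\subsection{Bounds in terms of the scattering coefficient}

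This subsection is needed only for parts (ii), (iv) and the case $k\ge1$ of (iii). A bounded set $\mathcal B\subset L^2$ is called equicontinuous if $\sup_{u\in\mathcal B}\int_{|\xi|>R}|\hat u|^2d\xi\to0$ as $R\to\infty$. For $k\ge1$, the recursion \eqref{mk} gives
$$
E_k(u):=\re\big(2i\,4^kI_{2k}(u)\big)=\|\partial_x^ku\|_{L^2}^2+R_k(u).
$$
Here $R_k$ is a sum of integrals of monomials with $2l\ge4$ factors and $b=2k+1-l$ derivatives in total. After integration by parts, no factor carries more than $k$ derivatives, and at most one carries exactly $k$. In this form $E_k$ is defined on $H^k$. The next lemma is in the spirit of \cite{KNV,BLP}.

\begin{lem}\label{coercive}
(a) If $u_n$ is bounded in $H^k$ and $u_n\to u$ in $L^2$, then $R_k(u_n)\to R_k(u)$.

(b) If $\mathcal B\subset H^k$ is bounded and equicontinuous in $L^2$, then $\|\partial_x^ku\|_{L^2}^2\le2E_k(u)+C(\mathcal B)$ on $\mathcal B$.
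\end{lem}

\begin{proof}
In (a), derivatives of order less than $k$ converge strongly in $L^2\cap L^\infty$, and the $k$-th derivative converges weakly in $L^2$. This suffices.

For (b), put $X=\|\partial_x^ku\|_{L^2}$ and $s=(2l-b/k)/(1-b/2k)$. Estimate each factor by the Gagliardo--Nirenberg inequality between $\|u\|_{L^s}$ and $X$. By H\"older's inequality, the integral of a monomial is at most
$$
C\|u\|_{L^s}^{2l-b/k}X^{b/k}\le C\|u\|_{L^\infty}^{2l-2}\|u\|_{L^2}^{(l-1)/k}X^{2-(l-1)/k}.
$$
Splitting $u$ into high and low frequencies gives $\|u\|_{L^\infty}\le\varepsilon X^{1/2k}+C_\varepsilon$ on $\mathcal B$, for every $\varepsilon>0$. Hence $|R_k|\le\frac12X^2+C(\mathcal B)$.
\end{proof}

We next show that $a_u$ controls equicontinuity. In the scalar case this is the theorem of \cite{HKV}. We keep from that paper the use of a gap in the frequency distribution, and from \cite{BP} the use of the argument of $a_u$. The proof below needs no B\"acklund transformations. Put
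$$
g_u(r)^2=\int_\R\min\Big\{\frac{|\xi|}r,\frac r{|\xi|}\Big\}^{1/2}|\hat u(\xi)|^2d\xi,
\qquad\text{so that}\qquad \int_0^\infty g_u(r)^2\,\frac{dr}r=4M(u).
$$
If $f\in L^1$ has bounded variation, then $|\hat f(\xi)|\le C\min\{\|f\|_{L^1},|\xi|^{-1}{\rm Var}f\}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{dual}
\Big|\int_\R uf\,dx\Big|\le Cg_u(1)\big(\|f\|_{L^1}+{\rm Var}f\big).
\end{equation}

\begin{lem}\label{gap}
There are positive constants $c(M)$ and $C(M)$ such that the following holds if $M(u)\le M$ and $g_u(r)\le c$.

(a) $\det\phi_2(x;\lambda)\ne0$ for $-\infty\le x<\infty$, $|\lambda|^2=r$ and $\pi/4\le\arg\lambda<\pi/2$.

(b) Let $L_u(\lambda)$ be the value at $x=-\infty$ of the logarithm of $\det\phi_2(x;\lambda)$ that is continuous in $x$ and vanishes at $+\infty$. Then
$$
\Big|L_u(\sqrt r\,e^{i\pi/4})+\frac i2\int_{|\xi|<r}|\hat u|^2d\xi\Big|\le Cg_u(r)^2 .
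$$
\end{lem}

\begin{proof}
By scaling, take $r=1$ and write $g=g_u(1)$.

(a) Every vector solution of \eqref{lax} satisfies
\begin{equation}\label{krein}
\partial_x\big(|\psi_2|^2-|\psi_1|^2\big)=-4\re\lambda\,\big(\im\lambda\,|\psi|^2+\re(\psi_1^*u\psi_2)\big).
\end{equation}
Suppose that $\det\phi_2(x_0)=0$. If $x_0$ is finite, there is a nonzero solution $\psi\in H^1(x_0,\infty)$ with $\psi_2(x_0)=0$. If $x_0=-\infty$, then $a_u=0$, and there is a nonzero solution in $H^1(\R)$. Take all norms on $(x_0,\infty)$. From
$$
\|\psi_x\|_{L^2}\le C\|\psi\|_{L^2}+C\|\psi\|_{L^\infty},\qquad \|\psi\|_{L^\infty}^2\le2\|\psi\|_{L^2}\|\psi_x\|_{L^2}
$$
we get $\|\psi_x\|_{L^2}\le C\|\psi\|_{L^2}$. Apply \eqref{dual} to $f=\psi_2\psi_1^*$, extended by zero to $x<x_0$. This gives
$$
\Big|\int_{x_0}^\infty\psi_1^*u\psi_2\,dx\Big|\le Cg\|\psi\|_{L^2}^2 .
$$
Since $\im\lambda\ge1/\sqrt2$, for small $c$ the right side of \eqref{krein} has a negative integral over $(x_0,\infty)$. The integral of the left side is $|\psi_1(x_0)|^2\ge0$, a contradiction.

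(b) Now $z=i$. The function $m=\phi_1\phi_2^{-1}$ solves \eqref{ric} and vanishes at $+\infty$, so
$$
m=\tilde m-\lambda\int_x^\infty e^{-2(y-x)}mu^*m\,dy,\qquad \tilde m=-\lambda\int_x^\infty e^{-2(y-x)}u\,dy .
$$
By \eqref{dual}, $\|\tilde m\|_{L^\infty}\le Cg$. A continuity argument starting from $x=+\infty$ gives $\|m\|_{L^\infty}\le Cg$, and then $\|m-\tilde m\|_{L^2}\le Cg^2$. Therefore
$$
L_u=\lambda\int_\R\tr(u^*m)\,dx=\int_\R\frac{|\hat u(\xi)|^2}{\xi+2i}\,d\xi+O(g^2).
$$
Finally, $\big|(\xi+2i)^{-1}+\frac i2\mathbf 1_{|\xi|<1}\big|\le\min\{|\xi|,|\xi|^{-1}\}$.
\end{proof}

\begin{prop}\label{equi}
Let $u,w\in L^1\cap L^2$ satisfy $a_u=a_w$ and $M(u)=M(w)\le M$. Then for all $R,\varepsilon>0$,
\begin{equation}\label{equiineq}
\int_{|\xi|>Re^{8M/\varepsilon}}|\hat w|^2d\xi\le\int_{|\xi|>R}|\hat u|^2d\xi+C(M)\varepsilon .
\end{equation}
\end{prop}

\begin{proof}
We may assume $\varepsilon\le c^2$. Choose $r\in[R,Re^{8M/\varepsilon}]$ with $g_u(r)^2+g_w(r)^2\le\varepsilon$. Let $\gamma$ be the path that runs from $0$ to $i\sqrt r$ along the imaginary axis, and then to $\sqrt re^{i\pi/4}$ along the circle.

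For an integrable potential, the kernel in Lemma \ref{jost} is bounded by $|z|\|u\|_{L^1}|u(s)|$. Hence $\phi_2$ is continuous in $x\in[-\infty,\infty]$ and in $\lambda$ in the closed first quadrant. For $\lambda\in i\R$, \eqref{krein} gives $\phi_2^*\phi_2=I+\phi_1^*\phi_1$. Together with Lemma \ref{gap}(a), this shows that $\det\phi_2\ne0$ on $[-\infty,\infty]\times\gamma$, for both potentials.

Thus $L_u$ and $L_w$ are continuous logarithms of the same function $a_u=a_w$ along $\gamma$. Both vanish at $\lambda=0$, so they coincide. By Lemma \ref{gap}(b), the masses of $\hat u$ and $\hat w$ in $|\xi|<r$ differ by at most $C\varepsilon$. The total masses are equal, and \eqref{equiineq} follows.
\end{proof}

\section{Formulation of the inverse problem}

The normalization of $J_w$ at spatial infinity may be lost in a weak limit. We therefore relax \eqref{Phi}. By a \emph{ray} we mean a half-line from the origin contained in $\Omega$.

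\begin{mydef}\label{defframe}
A frame for $u\in L^2$ is a matrix $K(x;\lambda)$, defined for large $\lambda$ on every ray, with two properties. First, $Ke^{-izx\sigma}$ solves \eqref{lax}. Second, on every ray, $K$ and $K^{-1}$ are bounded uniformly for $x\in\R$ and large $\lambda$.

We write $u\xrightarrow{\ \omega\ }w$ if there are frames $K_u,K_w$ for $u,w$ and a matrix function $\Phi$ such that $\Phi$ and $\Phi^{-1}$ are entire of finite order, $\Phi(0)=I$, and
$$
\Phi(\lambda)=K_w(0;\lambda)\,e^{-i\omega(\lambda^2)\sigma}K_u(0;\lambda)^{-1}
$$
for large $\lambda$ on every ray.
\end{mydef}

The Jost matrix is a frame, by Lemma \ref{jost} and Corollary \ref{limits}. We shall use the following form of Liouville's theorem: \emph{an entire function of finite order that is bounded on every ray is constant}. It follows from the Phragm\'en--Lindel\"of principle in finitely many narrow sectors.

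\begin{lem}\label{groupoid}
(a) If $u\xrightarrow{\omega}w$, then $w\xrightarrow{-\omega}u$.

(b) If $u\xrightarrow{\omega}w$ and $w\xrightarrow{\tilde\omega}v$, then $u\xrightarrow{\omega+\tilde\omega}v$.

(c) If $u\xrightarrow{0}w$, then $u=w$.

Consequently, for given $u$ and $\omega$ there is at most one $w$ with $u\xrightarrow{\omega}w$.
\end{lem}

\begin{proof}
For (a), replace $\Phi$ by $\Phi^{-1}$.

For (b), let $(K_u,K_w,\Phi)$ and $(\tilde K_w,K_v,\tilde\Phi)$ realize the two relations. Then $\tilde K_w^{-1}K_w=e^{-izx\sigma}D(\lambda)e^{izx\sigma}$ with $D$ independent of $x$. By \eqref{diag}, $D$ is block diagonal. Both $D$ and $D^{-1}$ are bounded for large $\lambda$ on every ray. Hence $K_vD$ is a frame for $v$, and
$$
\tilde\Phi\Phi=K_v(0)D\,e^{-i(\omega+\tilde\omega)\sigma}K_u(0)^{-1}.
$$

For (c), fix $x$. The entire function $T_w(x;\lambda)\Phi(\lambda)T_u(x;\lambda)^{-1}$ has finite order. For large $\lambda$ on every ray it equals $K_w(x;\lambda)K_u(x;\lambda)^{-1}$, which is bounded. It is therefore constant, and equal to its value $I$ at $\lambda=0$. Taking $x=0$ gives $\Phi=I$. Hence $T_w=T_u$, and $w=u$ by \eqref{lax}.
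\end{proof}

\begin{lem}\label{strong}
If the function \eqref{Phi} extends to an entire function of finite order, then $u\xrightarrow{\omega}w$.
\end{lem}

\begin{proof}
By Corollary \ref{limits}, $\Phi(0)=I$. The entire function $e^{i(p-q)\omega}\det\Phi=a_w/a_u$ has finite order and is bounded on every ray, so it equals $1$. Hence $\Phi^{-1}$ is entire of finite order too.
\end{proof}

\section{Inverse scattering transform}

\subsection{Solution for rational phases}

\begin{lem}\label{time}
Fix $\lambda\in\Omega$, $\beta\in\C$ and an interval $\mathcal I\ni0$. Let $u\in C^1(\mathcal I;L^2)$ and $V+i\beta\sigma\in C(\mathcal I;H^1)$ satisfy $U_t=V_x-[U,V]$. Then $J=J_{u(t)}$ satisfies
$$
J_t=VJ+i\beta J\sigma .
$$
In particular, if $a_{u(0)}(\lambda)\ne0$, then $J_{u(t)}(0)e^{-it\beta\sigma}J_{u(0)}(0)^{-1}$ is the solution of $\Phi_t=V|_{x=0}\Phi$ with $\Phi|_{t=0}=I$.
\end{lem}

\begin{proof}
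By Lemma \ref{jost}, $J\in C^1(\mathcal I;L^\infty)$. Put $Z=J_t-VJ-i\beta J\sigma$. The hypothesis on $V$ shows that $Ze^{-izx\sigma}$ solves \eqref{lax}. Since $V\to-i\beta\sigma$ as $|x|\to\infty$, each block column of $Z$ tends to zero at the end where that column of $J$ is normalized. It therefore solves the homogeneous form of the Volterra equations, and vanishes.
\end{proof}

Let $\omega\in\mathcal P_d$ and $\kappa\ge1$. We approximate $\omega$ by
\begin{equation}\label{omegak}
\omega_\kappa(z)=\omega(z)\prod_{l=1}^d\Big(1+\frac{z^2}{l^2\kappa^2}\Big)^{-1}.
\end{equation}
Then $\omega_\kappa\to\omega$ locally uniformly as $\kappa\to\infty$. Moreover, $|\omega_\kappa|\le|\omega|$ in $\mathcal D=\{z:\ |\im z|\le|\re z|\}$. Expansion in partial fractions gives
\begin{equation}\label{pf}
\frac{\omega_\kappa(\lambda^2)}\lambda=\sum_j\frac{c_j}{\lambda-\mu_j},\qquad c_j=O(\kappa^d),
\end{equation}
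where the $4d$ points $\mu_j\in\Omega_1$ are the roots of $\mu^4=-l^2\kappa^2$, $1\le l\le d$. The coefficients at $-\mu_j$ and $\bar\mu_j$ are $c_j$ and $\bar c_j$. On the open set of $u\in L^2$ with $a_u(\mu_j)\ne0$ for all $j$, define
$$
G_\kappa(u)=i\sum_j\frac{c_j}{\mu_j}\Pi_u(\mu_j).
$$
By \eqref{sym}, $G_\kappa$ is off-diagonal and anti-Hermitian, like $Q$. Hence
\begin{equation}\label{rat}
Q_t=\partial_xG_\kappa(u)=i\sum_jc_j\big[-i\mu_j\sigma+Q,\Pi_u(\mu_j)\big]
\end{equation}
is an evolution equation for $u$.

\begin{lem}\label{ratflow}
Let $u_0\in L^2$ satisfy $a_{u_0}(\mu_j)\ne0$ for all $j$. Then \eqref{rat} has a unique global solution $u_\kappa\in C^1(\R;L^2)$ with $u_\kappa(0)=u_0$. It has the following properties.

(a) $a_{u_\kappa(t)}=a_{u_0}$ and $M(u_\kappa(t))=M(u_0)$.

(b) $J_{u_\kappa(t)}(0)e^{-it\omega_\kappa\sigma}J_{u_0}(0)^{-1}$ extends holomorphically to $\C\setminus\{\mu_j\}$. The extension is bounded at infinity and equals $I$ at $\lambda=0$.

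(c) Inequality \eqref{equiineq} holds for $u=u_0$ and $w=u_\kappa(t)$.

(d) If $u_0\in H^\infty$, then $u_\kappa\in C^1(\R;H^\infty)$.
\end{lem}

\begin{proof}
By Lemma \ref{jost}, the right side of \eqref{rat} is a smooth vector field in $L^2$. It is bounded when $M(u)$ and all $|a_u(\mu_j)|^{-1}$ are bounded. So there is a unique local solution. Define
$$
V(\lambda)=-i\sum_j\frac{c_j\lambda}{\lambda-\mu_j}\Pi_u(\mu_j).
$$
Then $V+i\omega_\kappa\sigma\in H^1$ and $\tr V=-i\omega_\kappa\tr\sigma$. By \eqref{sym}, the matrix $\sum_jc_j\Pi_u(\mu_j)$ commutes with $\sigma$. Therefore
\begin{align*}
V_x-[U,V]&=-i\sum_j\frac{c_j\lambda}{\lambda-\mu_j}\big[U(\mu_j)-U(\lambda),\Pi_u(\mu_j)\big]\\
&=i\lambda\sum_jc_j\big[-i(\lambda+\mu_j)\sigma+Q,\Pi_u(\mu_j)\big]=\lambda Q_t=U_t .
\end{align*}
Lemma \ref{time} applies with $\beta=\omega_\kappa(z)$. It gives (b), since $V$ is rational in $\lambda$, bounded at infinity, and zero at $\lambda=0$.

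Lemma \ref{time} also gives $\partial_t\det J=0$ for $\lambda\ne\mu_j$, and hence on all of $\Omega$ by continuity. By Corollary \ref{limits}, $e^{-iM/2}$ is conserved. Since $M$ is continuous in $t$, it is conserved as well. This proves (a), and shows that the solution is global.

For (c), assume first that $u_0\in C_c^\infty$. By \eqref{Jbound}, along the solution,
$$
|\partial_xG_\kappa(u)|\le C\big(|u|+e^{-2|\cdot|}*|u|\big).
$$
Gronwall's inequality with the weights $\min\{1+|x|,n\}$, $n\to\infty$, shows that $xu_\kappa(t)\in L^2$. So $u_\kappa(t)\in L^1$, and Proposition \ref{equi} applies. General data follow by density and continuous dependence.

For (d), let $Y=\Pi_u(\mu_j)-\sigma$. It is bounded in $H^1$ along the solution. The equation $\partial_x\Pi_u=[U,\Pi_u]$ gives
$$
\|Y\|_{H^{k+1}}\le C(1+\|u\|_{H^k})(1+\|Y\|_{H^k}),\qquad k\ge1,
$$
and a similar estimate for differences. By induction, the vector field is locally Lipschitz in $H^k$. Its norm there is at most $C(1+\|u\|_{H^k})$, with $C$ controlled by $\|u\|_{H^{k-1}}$. Gronwall's inequality and induction on $k$ complete the proof.
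\end{proof}

\subsection{Passage to the limit}

The next lemma is the core of the existence proof. No compactness of the sequence $w_n$ is assumed.

\begin{lem}\label{compact}
Let $u_n\to u$ and $w_n\rightharpoonup w$ in $L^2$, with $a_{w_n}=a_{u_n}$. Let $\omega_n$ be rational functions that converge locally uniformly in $\C$ to $\omega\in\mathcal P_d$ and satisfy $|\omega_n|\le C(1+|z|)^d$ in $\mathcal D$. Suppose that
$$
\Phi_n(\lambda)=J_{w_n}(0;\lambda)e^{-i\omega_n(\lambda^2)\sigma}J_{u_n}(0;\lambda)^{-1}
$$
extends holomorphically away from the poles of $\omega_n(\lambda^2)$, with $\Phi_n(0)=I$. Suppose also that $|\Phi_n|\le C_n\exp(C_n|\lambda|^{2d})$ for $\lambda^2\in\mathcal D$, where $C_n$ may depend on $n$.

Then $u\xrightarrow{\omega}w$. Moreover, a subsequence of $\Phi_n$ converges locally uniformly to an entire function $\Phi$ with $|\Phi|\le C\exp(C|\lambda|^{2d})$.
\end{lem}

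\begin{proof}
By Corollary \ref{limits}, $a_u$ has at most countably many zeros. Choose $0<\theta<\pi/(8d)$ such that $a_u$ has no zeros on the boundary rays of the four sectors
$$
\Gamma_\zeta=\{\lambda:\ |\arg(\lambda/\zeta)|\le\theta\},\qquad \zeta\in\{1,i,-1,-i\}.
$$
In these sectors $\lambda^2\in\mathcal D$. The closure of their complement, minus the origin, is $\Omega_\delta$ with $\delta=\sin2\theta$. By \eqref{Jbound}, $J_{w_n}$ and $J_{u_n}$ are uniformly bounded in $\Omega_\delta$, and $a_{u_n}\to a_u$ uniformly there. By Corollary \ref{limits}, there are $c,R_0>0$ such that, for large $n$, $|a_{u_n}|\ge c$ on the eight rays and on $\Omega_\delta\cap\{|\lambda|\ge R_0\}$. On these sets,
\begin{equation}\label{raybound}
|\Phi_n(\lambda)|\le Ce^{|\omega_n(\lambda^2)|}.
\end{equation}

In $\Gamma_\zeta$ we have $\re(\lambda/\zeta)^{2d}\ge|\lambda|^{2d}/\sqrt2$. Hence, for a large constant $A$ independent of $n$, the functions $\Phi_n(\lambda)\exp(-A(\lambda/\zeta)^{2d})$ are uniformly bounded on $\partial\Gamma_\zeta$. They are holomorphic in $\Gamma_\zeta$ and of order at most $2d<\pi/(2\theta)$. By the Phragm\'en--Lindel\"of principle, they obey the same bound in $\Gamma_\zeta$. Combining this with \eqref{raybound}, we get
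$$
\limsup_{n\to\infty}\max_{|\lambda|=R}|\Phi_n(\lambda)|\le C\exp(CR^{2d}),\qquad R\ge R_0 .
$$
For large $n$ there are no poles in $|\lambda|\le R$. By the maximum principle and Montel's theorem, a subsequence converges locally uniformly to an entire function $\Phi$ with the stated bound and $\Phi(0)=I$. Since $\det\Phi_n=e^{-i(p-q)\omega_n}$, we have $\det\Phi=e^{-i(p-q)\omega}$. So $\Phi^{-1}$ is entire of finite order.

It remains to find a frame for $w$. For fixed $\lambda\in\Omega$, \eqref{weakT} gives
$$
J_{w_n}(x)=T_{w_n}(x)\,\Phi_n\,J_{u_n}(0)\,e^{i(zx+\omega_n)\sigma}
\ \longrightarrow\ K(x):=T_w(x)\,\Phi\,J_u(0)\,e^{i(zx+\omega)\sigma}.
$$
The limit inherits the bound in \eqref{Jbound}, and $\det K=a_u$. By Corollary \ref{limits}, $K$ is a frame for $w$. Finally, $\Phi=K(0)e^{-i\omega\sigma}J_u(0)^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\noindent{\bf Step 1: existence and conservation of mass.}
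Let $u\in L^2$ and $\omega\in\mathcal P_d$. By Corollary \ref{limits}, Lemma \ref{ratflow} applies with $u_0=u$ for all large $\kappa$. Fix $t\in\R$. The family $u_\kappa(t)$ is bounded in $L^2$. By Lemma \ref{compact}, applied with the phases $t\omega_\kappa$, each of its weak limit points $w$ as $\kappa\to\infty$ satisfies $u\xrightarrow{t\omega}w$. By Lemma \ref{groupoid}, there is only one such $w$. We denote it by $S_{t\omega}u$.

The group law in (i) follows from Lemma \ref{groupoid}. Lower semicontinuity of the norm gives $M(S_\omega u)\le M(u)$ for all $u$ and $\omega$. Hence
$$
M(u)=M(S_{-\omega}S_\omega u)\le M(S_\omega u)\le M(u).
$$
This proves (i). It also shows that $u_\kappa(t)\to S_{t\omega}u$ strongly in $L^2$.

By strong convergence and \eqref{Jbound}, the Jost matrices converge. Therefore $w=S_\omega u$ satisfies $a_w=a_u$ and \eqref{equiineq}. Moreover, the function \eqref{Phi} is the entire function from Lemma \ref{compact}, so that
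\begin{equation}\label{order}
|\Phi(\lambda)|\le C\exp(C|\lambda|^{2d}).
\end{equation}
Lemmas \ref{groupoid} and \ref{strong} show that no other $w$ makes \eqref{Phi} entire of finite order. The first assertion of the theorem is proved.

\medskip\noindent{\bf Step 2: continuity in $L^2$.}
Let $(\omega_n,u_n)\to(\omega,u)$ in $\mathcal P_d\times L^2$, and put $w_n=S_{\omega_n}u_n$. By \eqref{order}, Lemma \ref{compact} applies along every weakly convergent subsequence. So $w_n\rightharpoonup S_\omega u$. Since
$$
M(w_n)=M(u_n)\to M(u)=M(S_\omega u),
$$
the convergence is strong. This is (iii) for $k=0$.

\medskip\noindent{\bf Step 3: smooth solutions.}
Let $u_0\in H^\infty$. By Lemma \ref{ratflow}(c), the functions $u_\kappa(t)$, for all $t$ and all large $\kappa$, form an equicontinuous set. By Lemma \ref{ratflow}(a),(d) and \eqref{exp}, we have $E_k(u_\kappa(t))=E_k(u_0)$. Lemma \ref{coercive} shows that this set is bounded in every $H^k$. By interpolation, $u_\kappa(t)\to u(t)=S_{t\omega}u_0$ in $H^\infty$, and $u\in C(\R;H^\infty)$.

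Insert the expansion \eqref{exp} with $K=2d$ into the definition of $G_\kappa$. Since $c_j=O(\kappa^d)$ and $|\mu_j|\ge\sqrt\kappa$,
$$
G_\kappa(u_\kappa)=i\sum_{k<2d}\Big(\sum_jc_j\mu_j^{-k-1}\Big)\Pi_k(u_\kappa)+O(\kappa^{-1/2})\quad\text{in }L^\infty .
$$
By \eqref{pf}, $-\sum_jc_j\mu_j^{-k-1}$ is the Taylor coefficient of $\lambda^k$ in $\omega_\kappa(\lambda^2)/\lambda$. It tends to $\alpha_n$ if $k=2n-1$, and vanishes if $k$ is even. Hence $G_\kappa(u_\kappa(t))\to-i\sum_n\alpha_n\Pi_{2n-1}(u(t))$ in $L^\infty$, boundedly in $t$. Passing to the limit in \eqref{rat}, we find that $u$ solves \eqref{hier}. The equation then gives $u\in C^\infty(\R;H^\infty)$.

Conversely, let $u\in C(\mathcal I;H^\infty)$ solve \eqref{hier} on an interval $\mathcal I\ni0$, and put
$$
V=-i\sum_{n=1}^d\alpha_n\sum_{k<2n}\Pi_k\lambda^{2n-k}.
$$
The recursion \eqref{rec} and the identity $[\sigma,\Pi_{2n}]=0$ give
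$$
V_x-[U,V]=-i\lambda\sum_n\alpha_n\partial_x\Pi_{2n-1}=U_t .
$$
Apply Lemma \ref{time} with $\beta=\omega(z)$. The matrix $J_{u(t)}(0)e^{-it\omega\sigma}J_{u(0)}(0)^{-1}$ solves a linear differential equation in $t$ whose coefficients are polynomials in $\lambda$. It is therefore entire of finite order, and $u(t)=S_{t\omega}u(0)$ by Step 1. This proves (ii).

\medskip\noindent{\bf Step 4: Sobolev spaces.}
Fix $k\ge1$ and $\rho>0$. By \eqref{equiineq}, the set
$$
\{S_\omega u:\ \omega\in\mathcal P,\ u\in H^\infty,\ \|u\|_{H^k}\le\rho\}
$$
is equicontinuous. By Step 3, $E_k(S_\omega u)=E_k(u)$ for these $u$. Lemma \ref{coercive}(b) gives (iv) for $u\in H^\infty$. Density and Step 2 give it for all $u\in H^k$.

Let $u\in H^k$, and approximate it in $H^k$ by functions in $H^\infty$. Lemma \ref{coercive}(a) and weak lower semicontinuity give $E_k(S_\omega u)\le E_k(u)$. Applying this inequality to $S_{-\omega}$, we obtain equality.

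Finally, let $(\omega_n,u_n)\to(\omega,u)$ in $\mathcal P_d\times H^k$. The sequence $w_n=S_{\omega_n}u_n$ is bounded in $H^k$ and converges to $w=S_\omega u$ in $L^2$. Also
$$
E_k(w_n)=E_k(u_n)\to E_k(u)=E_k(w).
$$
By Lemma \ref{coercive}(a), $\|\partial_x^kw_n\|_{L^2}\to\|\partial_x^kw\|_{L^2}$. Hence $w_n\to w$ in $H^k$. This completes (iii), and with it the proof of Theorem \ref{main}. \qed

\end{document}
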